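\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\e}{\mathbf{e}}

\title[Trading cores for dimensions]{Trading cores for dimensions: hyperbolic groups embed in the Brin--Thompson groups $nV$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\flushleft {\it Abstract:}}\\
We prove that every Gromov hyperbolic group embeds in the Brin--Thompson group $nV$ for some $n$. So does every finitely generated contracting self-similar group, and hence every finitely generated virtually nilpotent group. In particular, $nV$ has infinite Kazhdan subgroups once $n$ is large. These results are cases of one theorem about groups of automatic permutations of a regular language. Its proof rests on an action of $\Z^k$ by prefix replacements which simulates itself at a larger scale.

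\tableofcontents

\section{Introduction}

We show that every hyperbolic group is a subgroup of one of Brin's higher-dimensional Thompson groups.

Bleak, Cameron, Maissel, Navas and Olukoya \cite{BCMNO} locate the Higman--Thompson groups and their automorphism groups inside the rational group of Grigorchuk, Nekrashevych and Sushchanski\u{\i} \cite{GNS}. Their tool is the \emph{core} of a transducer, the part which is still active after a long input. The automorphisms come from bi-synchronizing transducers. The Higman--Thompson group itself comes from those whose core is the identity, so that only a bounded prefix is ever rewritten.

A trivial core is a severe restriction. Thompson's group $V$ has no distorted cyclic subgroup \cite{Cent}, so it does not contain the Heisenberg group. It has the Haagerup property \cite{Farley}, so it has no infinite Kazhdan subgroup. With non-trivial cores, the rational group contains all contracting self-similar groups and all hyperbolic groups \cite{BBM2}. Brin's groups $nV$ enlarge $V$ in a different direction: they still rewrite only bounded prefixes, but they do so on $n$ sequences at once. Our results say that, for a large class of groups, the work of a core can be done by extra dimensions instead.

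The proof has three steps. Firstly, we realise a given $k$-dimensional substitution by an action of $\Z^k$ through prefix replacements. Secondly, we draw the spheres of a hyperbolic group inside $\Z^k$, so that each sphere comes from an earlier one by a substitution. Finally, we let the group act by walking around these drawings.

\subsection{Cantor cubes and groups}
Let $\CC=\{0,1\}^\omega$. The group $nV$ consists of the homeomorphisms of $\CC^n$ which, near each point, have the form
\[(u_1x_1,\dots,u_nx_n)\mapsto(v_1x_1,\dots,v_nx_n)\]
for fixed finite words $u_i,v_i$. Thus $1V=V$, and $nV$ embeds in $(n+1)V$. These groups were introduced in \cite{Brin}. They are simple \cite{Brin2} and of type $F_\infty$ \cite{FMWZ}, and Elliott \cite{Elliott} has extended the description of automorphisms in \cite{BCMNO} to them.

\subsection{Discussion and statements of results}

\begin{theorem}\label{thm:hyp}
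Every hyperbolic group embeds in $nV$ for some $n$.
\end{theorem}

\begin{theorem}\label{thm:contr}
Every finitely generated contracting self-similar group embeds in $nV$ for some $n$. So does every finitely generated virtually nilpotent group.
\end{theorem}

Cocompact lattices in $\mathrm{Sp}(2,1)$ are infinite, hyperbolic, and have property (T) \cite{BHV}. This gives the following.

\begin{cor}
For all large $n$, the group $nV$ contains the integral Heisenberg group and an infinite Kazhdan group. In particular, it does not have the Haagerup property.
\end{cor}

The closest earlier result is due to Belk, Bleak and Matucci \cite{BBM1}, who embed every right-angled Artin group in some $nV$. Salo \cite{Salo} shows that $2V$ suffices. With Agol's theorem \cite{Agol}, this covers the hyperbolic groups which act properly and cocompactly on CAT(0) cube complexes. That route cannot reach an infinite Kazhdan group or the Heisenberg group. Callard and Salo \cite{CS} found a distorted element in $2V$. As far as we know, the general hyperbolic case and the Heisenberg group have both remained open.

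Hyperbolic groups and contracting groups are known to embed in finitely presented simple groups \cite{BBMZ,BM}, and a recent preprint \cite{OAI} gives simple overgroups of type $F_\infty$ for all finitely generated groups with solvable word problem. The point of our theorems is that the simple overgroup can be taken from one fixed, classical sequence.

We borrow several ideas. Machines which call or simulate themselves go back to Hooper \cite{Hooper}, G\'acs \cite{Gacs}, and Durand, Romashchenko and Shen \cite{DRS}. The new difficulty here is that $k$ simulations must commute exactly, on all inputs, including meaningless ones. We meet it with a form of the Eilenberg swindle. Section~\ref{sec:lattice} is a finite-state version of Assouad's embedding theorem \cite{Assouad}, and uses Cannon's idea of cone types and the collared tiles of \cite{AP}. A geometric counterpart of Theorem~\ref{thm:hyp}, with no group action, is the embedding of hyperbolic groups in products of trees \cite{BDS}.

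\section{Language, Notation, and Groups}

We use right actions, so $gh$ means first $g$ and then $h$.

\subsection{Prefix maps}
A \emph{stack space} of dimension $n$ is a clopen subset of $E\times\CC^n$, where $E$ is finite. We call the $n$ Cantor coordinates \emph{stacks}. A \emph{prefix map} between stack spaces is one which, near each point, has the form
\[(e,u_1x_1,\dots,u_nx_n)\mapsto(e',v_1x_1,\dots,v_nx_n).\]
Composites of prefix maps are prefix maps, as are inverses of bijective ones. A non-empty stack space is a finite disjoint union of copies of $\CC^n$, and $\CC^n\sqcup\CC^n\cong\CC^n$ by a prefix map. Its group of bijective prefix maps is therefore isomorphic to $nV$.

\subsection{Contracting languages}
Let $\LL$ be a non-empty, prefix-closed regular language. Write $u[j]$ for the prefix of $u$ of length $j$. A relation on $\LL$ is \emph{regular} if it is recognised by a finite automaton which reads two words in step from the left, padding the shorter one.

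\begin{definition}
A \emph{contracting adjacency} on $\LL$ is a reflexive, symmetric, regular relation $\sim$, relating only words of equal length, such that:
\begin{enumerate}
\item[(C1)] the number of words adjacent to a given word is bounded;
\item[(C2)] for each $N$ there is $m$ such that, if $u$ and $v$ are joined by a chain of at most $N$ adjacencies, then $u[j]\sim v[j]$ for all $j\le|u|-m$.
\end{enumerate}
A permutation $g$ of $\LL$ is \emph{admissible} if its graph is regular and there is $m$ such that, for all $u$, we have $\bigl||ug|-|u|\bigr|\le m$ and $u[j]\sim(ug)[j]$ for all $j\le|u|-m$.
\end{definition}

The inverse of an admissible permutation is admissible. Both theorems of the introduction will follow from the next one.

\begin{theorem}\label{thm:main}
Let $\LL$ have a contracting adjacency. Any group generated by finitely many admissible permutations of $\LL$ embeds in $nV$ for some $n$.
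\end{theorem}

\subsection{Substitutions and labelled spaces}
Fix $k\ge1$ and $L\ge2$, and put $P=\{0,\dots,L-1\}^k$. Let $\e_1,\dots,\e_k$ be the basis of $\Z^k$, let $\mathbf 1$ be their sum, and let $\|\cdot\|$ be the supremum norm. Integer parts of vectors are taken coordinatewise. A \emph{cell} is a product $F_1\times\dots\times F_k$ in which each $F_i$ consists of one integer or of two consecutive integers.

A \emph{substitution} on a finite set $A$ is a family of maps $\sigma_p:A\to A$, for $p\in P$. It sends $c:\Z^k\to A$ to $c^\sigma$, where $c^\sigma(La+p)=\sigma_p(c(a))$.

A \emph{labelled space} is a finite set or stack space $Y$, with an action $y\mapsto y+a$ of $\Z^k$ and a locally constant map $\ell:Y\to A$. For a stack space we require the action to be by prefix maps. A \emph{pattern} of $Y$ is a function on a cell of the form $a\mapsto\ell(y+a)$. Patterns of a function $c:\Z^k\to A$ are defined likewise. A \emph{morphism} is an equivariant, label-preserving map which is a prefix map, or is locally constant if its target is finite.

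The \emph{refinement} of $Y$ is $Y^\sigma=P\times Y$, with $\ell(p,y)=\sigma_p(\ell(y))$ and
\[(p,y)+a=(p',y+t),\qquad\text{where }p+a=p'+Lt,\ p'\in P.\]

\section{An Action Which Simulates Itself}\label{sec:machine}

The goal of this section is the following proposition.

\begin{prop}\label{prop:machine}
Suppose $L\ge2k+13$. Let $\Omega$ be a non-empty finite labelled space such that every pattern of $\Omega^\sigma$ is a pattern of $\Omega$. Then there are labelled stack spaces $Z$ and $\Phi$, of dimension $M=3k2^{k-1}+1$, such that:
\begin{enumerate}
\item every pattern of $Z$ is a pattern of $\Omega$;
\item there is a surjective morphism $\Phi\to\Omega$;
\item $Z\cong(Z\sqcup\Phi)^\sigma$.
\end{enumerate}
\end{prop}

Here is the idea. Point (3) asks for something like an odometer, whose carries have unbounded length. To avoid these, a point of $Z$ consists of one \emph{register} and $M$ stacks, and the stacks hold another point of $Z$. One step of the stored point is carried out piece by piece during $L$ steps of the outer one. For this, the register holds a guess at what the stored point is about to do. Wrong guesses cannot be excluded, so we give them orbits too: they follow their guess for ever, and make up $\Phi$. The points with correct guesses travel hidden among the wrong ones, at the price of one bit on a stack, and hop from guess to guess as they go.

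The construction refers to itself. We therefore define all the finite data formally first, and only afterwards say what it does.

\subsection{Instructions, plans, and modes}
Put $\rho=k+6$, and for $x\in\Z^k$ set
\[B_r(x)=\{\lfloor y/L\rfloor: y\in\Z^k,\ \|y-x\|\le r\}.\]
This is a cell when $r\le\rho$.

\begin{definition}
An \emph{instruction} is one of the following symbols:
\begin{enumerate}
\item the \emph{idle} instruction $1$;
\item a \emph{translation} $T^j_{\pm\e_i}$, with $1\le j\le M$;
\item a \emph{hop} $(j;x,\varphi;F,q;F',q')$, where $0\le j\le M$, where $q,q'\in\{1,\dots,M\}\setminus\{j\}$, where $x,\varphi\in\Z^k$, and where $F,F'$ are cells which both contain $\varphi$ and $\lfloor x/L\rfloor$.
\end{enumerate}
For $b\in\Z^k$, we identify this hop with the one obtained by adding $Lb$ to $x$ and $b$ to $\varphi$, $F$ and $F'$.
\end{definition}

There are finitely many instructions. The stacks \emph{named} by an instruction are the non-zero numbers among its $j,q,q'$. We invert a translation by changing its sign, and a hop by exchanging $(F,q)$ with $(F',q')$.

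A hop with $j=0$ is \emph{primary}. Its \emph{margin} is the largest $r\le\rho$ with $B_r(x)\subseteq F\cap F'$. If $\alpha$ is a primary hop of margin at least $\|a\|$, let $\alpha^a$ be the result of replacing $x$ by $x+a$. This lowers the margin by at most $\|a\|$. If $\alpha$ is a primary hop which does not name the stack $q$, let $\alpha^{[q]}$ be the result of replacing $j=0$ by $j=q$. For all other instructions put $\alpha^a=\alpha^{[q]}=\alpha$.

A \emph{plan} on $U\subseteq\Z^k$ consists of labels $c:U\to A$, and an instruction $\lambda(t,i)$ for each edge $\{t,t+\e_i\}\subseteq U$. Plans can be restricted. They can also be translated, by moving the vertices and edges and leaving the instructions as they are.

\medskip\noindent{\it Refining a plan.}
Let $\mu=(c,\lambda)$ be a plan on $\Z^k$ whose primary hops have margin at least $4$. For $x\in\Z^k$ put
\[\varphi(x)=\lfloor x/L\rfloor,\qquad\tau(x)=\lfloor(x+\mathbf1)/L\rfloor,\qquad F(x)=B_\rho(x).\]
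Let $q(x)$ be the least stack not named by $\lambda$ on any edge of $B_2(x)$. It exists because a cell has at most $k2^{k-1}$ edges.

As $x$ moves to $x'=x+\e_i$, the functions $\varphi$, $\tau$, $B_2$ and $F$ change exactly when $x'_i$ is congruent modulo $L$ to $0$, $-1$, $\pm2$ and $\pm\rho$ respectively. So at most one of them changes. The plan $\mu^\sigma$ has labels $c^\sigma$. Writing $\varphi,\tau,q$ for the values at $x$, its instruction on the edge $\{x,x'\}$ is
\[
\begin{cases}
T^q_{\e_i}&\text{if $\varphi$ changes,}\\
\bigl(\lambda(\tau,i)^{\varphi-\tau}\bigr)^{[q]}&\text{if $\tau$ changes,}\\
(0;x,\varphi;F(x),q;F(x'),q(x'))&\text{if $B_2$ or $F$ changes,}\\
1&\text{otherwise.}
\end{cases}
\]
In the second case the edge $\{\tau,\tau+\e_i\}$ lies in $B_2(x)$, so its instruction does not name $q$. The primary hops of $\mu^\sigma$ have margin at least $\rho-1$. Translating $\mu$ by $b$ translates $\mu^\sigma$ by $Lb$. We also have:
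\begin{equation}\label{eq:local}
\text{$\mu^\sigma$ on $\{y:\|y-x\|\le1\}$ depends only on $\mu$ on $B_3(x)$.}
\end{equation}

\medskip\noindent{\it Extending a plan.}
Fix $\Pi\ge2k+4$ such that $\Pi\Z^k$ acts trivially on $\Omega$. Let $(c,\lambda)$ be a plan on a cell $F$, where $c$ is a pattern of $\Omega$ and the primary hops have margin at least $\rho-1$. We extend it to a periodic plan.

Define $f:\Z^k\to F$ by letting $f(t)_j$ be the point of $F_j$ nearest to $t_j$ if $\operatorname{dist}(t,F)<j$, and $\min F_j$ otherwise. Then $f$ is the identity on $F$, and is constant at distance $k$ or more from $F$. It also sends the ends of an edge to equal or adjacent vertices. Indeed, if $t_i$ and $t_i+1$ both lie in $F_i$, then the step $\e_i$ preserves the distance to $F$, and can change only the coordinate $i$. Otherwise the step preserves all the nearest points, and the change of distance affects at most one $j$.

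Give the edge from $t$ to $t'=t+\e_i$ the instruction
\[
\begin{cases}
\lambda(f(t),j)^{\,t-f(t)}&\text{if }f(t')=f(t)+\e_j,\\
\bigl(\lambda(f(t'),j)^{-1}\bigr)^{t-f(t')}&\text{if }f(t)=f(t')+\e_j,\\
1&\text{if }f(t)=f(t').
\end{cases}
\]
All instructions which are not idle lie within distance $k$ of $F$. Repeat these with period $\Pi$ in every direction. Choose $y\in\Omega$ with $\ell(y+t)=c(t)$ on $F$, and use the labels $\ell(y+t)$ on all of $\Z^k$. The resulting plan, together with $y$, is the \emph{host} of $(c,\lambda)$. We make the choices of $y$ compatibly with translation. The host agrees with $(c,\lambda)$ on $F$, and its primary hops have margin at least $\rho-1-(k+1)=4$.

\medskip\noindent{\it Modes and registers.}
Consider plans on $\Z^k$ equipped with a point $y\in\Omega$ which supplies their labels. Let $\MM$ be the smallest set of these such that:
\begin{itemize}
\item for each $y\in\Omega$, the plan with point $y$ and all instructions idle is in $\MM$;
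\item if $\mu\in\MM$, then so is the host of the restriction to any cell of any translate of $\mu^\sigma$.
\end{itemize}
The hypothesis on $\Omega$ ensures that these hosts exist. The set $\MM$ is finite and translation invariant. We call its elements \emph{modes}.

A \emph{register} is a pair $[x,\mu]$ with $x\in\Z^k$ and $\mu\in\MM$. We identify $[x,\mu]$ with $[x+Lb,\mu']$, where $\mu'$ is $\mu$ translated by $b$. The registers form a finite set $\RR$, on which $\Z^k$ acts by $[x,\mu]+a=[x+a,\mu]$. The \emph{view} of $[x,\mu]$ is the plan $\mu^\sigma$ translated by $-x$.

\subsection{Running the instructions}
Put $Z=\RR\times\CC^M$. The \emph{register} and \emph{view} of a point of $Z$ are those of its first coordinate. Fix a complete binary prefix code for $\RR$. We can then push a register onto a stack, and this is a bijection $\RR\times\CC\to\CC$. So every stack has a top register.

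The idle instruction acts as the identity, and $T^j_a$ adds $a$ to the top register of stack $j$. We write $T_a$ for the map which adds $a$ to the first coordinate.

To define the hops, put $\widehat Z=(\RR\times Z)\sqcup Z$. We call the points of the first summand \emph{decoys}, and write $z^*$ for the point $z$ of the second. Let $x\in\Z^k$, let $F$ be a cell, let $\varphi\in F$, and let $q$ be a stack. For $z\in Z$, translate the view of $z$ by $\varphi$, restrict it to $F$, and take its host $\mu$. Set $H(z)=[x,\mu]$. This depends only on the view of $z$ on the unit ball.

For a binary word $w$, let $z\langle w\rangle\in\CC^M$ be obtained from the stacks of $z$ by pushing first $w$, and then the register of $z$, onto stack $q$. Define the \emph{chart} $\chi=\chi(x,\varphi,F,q):\widehat Z\to Z$ by
\begin{align*}
z^*&\mapsto(H(z),z\langle0\rangle),\\
(H(z),z)&\mapsto(H(z),z\langle1\rangle),\\
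(R,z)&\mapsto(R,z\langle\varepsilon\rangle)\qquad\text{if }R\ne H(z),
\end{align*}
where $\varepsilon$ is the empty word. This is a bijective prefix map. To invert it, pop a register from stack $q$, compute $H$ from that register, and pop one further bit if the result equals the first coordinate.

The primary hop $(0;x,\varphi;F,q;F',q')$ acts on $Z$ as
\[\chi(x,\varphi,F,q)^{-1}\,\chi(x,\varphi,F',q').\]
It reads and alters only the first coordinate and the stacks $q,q'$. A hop with $j\ne0$ acts in the same way, with the top register of stack $j$ in place of the first coordinate.

For $g:Z\to Z$, let $\overline g$ act on $\widehat Z$ by $(R,z)\mapsto(R,zg)$ and $z^*\mapsto(zg)^*$. Let $\widehat T_a$ send $(R,z)$ to $(R+a,z)$ and fix each $z^*$. It commutes with every $\overline g$.

\begin{lemma}\label{lem:rules}
The following hold.
\begin{enumerate}
\item $\chi(x,\varphi,F,q)\,T_a=\widehat T_a\,\chi(x+a,\varphi,F,q)$. Consequently $\alpha^a$ acts as $T_a^{-1}\alpha T_a$.
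\item A primary hop of margin at least $r$ either preserves the register of a point, or changes it from $[x,\mu]$ to $[x,\mu']$. Here $x$ is the vector in the hop, and $\mu,\mu'$ agree on $B_r(x)$. If $r\ge3$, the hop preserves the view on the unit ball.
\item If $\varphi,\varphi+\e_i\in F$, then $\chi(x,\varphi,F,q)\,T^q_{\e_i}=\overline{T_{\e_i}}\,\chi(x,\varphi+\e_i,F,q)$.
\item Suppose the instruction $\alpha$ does not name $q$, and has margin at least $3$ if it is a primary hop. Then $\chi\,\alpha^{[q]}=\overline\alpha\,\chi$ for every chart $\chi$ using stack $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $x$ by $x+a$ adds $a$ to $H(z)$, which gives (1).

For (2), decode the point using the first chart of the hop. A decoy keeps its register. For a point $z^*$, the two registers carry the hosts of the restrictions of one plan to $F$ and to $F'$, and these agree on $F\cap F'$. The last assertion follows from \eqref{eq:local}.

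For (3), the value $H(z)$ computed with $\varphi$ equals $H(zT_{\e_i})$ computed with $\varphi+\e_i$. So the same line of the definition of the chart applies on both sides, and the two sides agree.

For (4), we have $H(z\alpha)=H(z)$. This follows from (2) if $\alpha$ is a primary hop, and otherwise $\alpha$ does not touch the register. Since $\alpha$ does not touch stack $q$, the point $(z\alpha)\langle w\rangle$ is obtained from $z\langle w\rangle$ by $\alpha^{[q]}$.
\end{proof}

\subsection{Flatness}
The \emph{steps} of a plan are the maps $\beta(t,i)=\lambda(t,i)T_{\e_i}$ of $Z$. The plan is \emph{flat} if
\[\beta(t,i)\,\beta(t+\e_i,j)=\beta(t,j)\,\beta(t+\e_j,i)\]
for every square in its domain. On a cell or on $\Z^k$, this is the same as having bijections $g(t)$ with $g(t+\e_i)=g(t)\beta(t,i)$. These are identities on the whole of $Z$, whether or not the plan is a correct guess.

For a flat mode $\mu$, normalise $g(0)=1$ and define
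\[\Psi^\mu_x=\overline{g(\tau)\,T_{\varphi-\tau}}\;\chi(x,\varphi,F,q):\widehat Z\to Z,\]
where $\varphi,\tau,F,q$ take their values at $x$. Write $\beta^\sigma(x,i)$ for the steps of $\mu^\sigma$.

\begin{lemma}\label{lem:flat}
Every mode $\mu$ is flat, its refinement $\mu^\sigma$ is flat, and
\begin{equation}\label{eq:gauge}
\Psi^\mu_x\,\beta^\sigma(x,i)=\widehat T_{\e_i}\,\Psi^\mu_{x+\e_i}.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on the generation of $\MM$. The idle modes are flat. Suppose $\mu$ is flat, and let $\alpha$ be the instruction of $\mu^\sigma$ on the edge from $x$ to $x'=x+\e_i$. With primes denoting values at $x'$, we claim that
\[\Psi^\mu_x\,\alpha=\overline{g(\tau')\,T_{\varphi'-\tau'}}\;\chi(x,\varphi',F',q').\]
If $\varphi$ changes, this is Lemma~\ref{lem:rules}(3). If $\tau$ changes, then
\[g(\tau')\,T_{\varphi-\tau'}=g(\tau)\,T_{\varphi-\tau}\;\lambda(\tau,i)^{\varphi-\tau}.\]
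The last factor does not name $q$, and has margin at least $3$ if it is a primary hop, so Lemma~\ref{lem:rules}(4) applies. If $B_2$ or $F$ changes, the claim is the definition of the hop. In the remaining case nothing changes.

Multiplying by $T_{\e_i}$ and using Lemma~\ref{lem:rules}(1) gives \eqref{eq:gauge}. Hence
\[\beta^\sigma(x,i)=(\widehat T_x\Psi^\mu_x)^{-1}(\widehat T_{x'}\Psi^\mu_{x'}),\]
and $\mu^\sigma$ is flat.

It remains to see that the host of a flat plan on a cell is flat. Choose bijections $g$ for that plan, and put $G(t)=g(f(t))\,T_{t-f(t)}$. In each of the three cases in the definition of the host, the step from $t$ to $t'$ is $G(t)^{-1}G(t')$. So the plan is flat before the periodic repetition. It is flat afterwards, as no square meets two of the copies.
\end{proof}

\subsection{The action on $Z$}

\begin{proof}[Proof of Proposition~\ref{prop:machine}]
Let $z\in Z$ have register $[x,\mu]$, where $\mu$ has labels $c$. Using the steps of $\mu^\sigma$, define
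\[z+\e_i=z\,\beta^\sigma(x,i),\qquad z-\e_i=z\,\beta^\sigma(x-\e_i,i)^{-1},\qquad\ell(z)=c^\sigma(x).\]
The first two are prefix maps. Apply them repeatedly, keeping the total displacement in the unit ball. Each primary hop which we use has its vector within distance $1$ of $x$, and has margin at least $4$. By Lemma~\ref{lem:rules}(2), the register keeps the form $[y,\mu']$ with $\mu'=\mu$ on $B_3(x)$. By \eqref{eq:local}, all the steps and labels which we meet are those of $\mu^\sigma$.

It follows that $z\mapsto z\pm\e_i$ are mutually inverse. By flatness they commute, so we have an action of $\Z^k$. Moreover $\ell(z+a)=c^\sigma(x+a)$ for $\|a\|\le1$, which proves point (1).

Put $\Phi=\MM\times Z$. For a mode $\mu$ with steps $\beta$ and point $y$, define
\[(\mu,z)+\e_i=(\mu^+,z\,\beta(0,i)),\qquad\ell(\mu,z)=\ell(y),\]
where $\mu^+$ is $\mu$ translated by $-\e_i$. This is an action because modes are flat. The map $(\mu,z)\mapsto y$ gives point (2).

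For point (3), let $x\in P$, so that $\varphi(x)=0$. Write $H_x$ for the function $H$ of the charts $\chi(x,0,F(x),q)$. The map $g(\tau)T_{-\tau}$ is the product of the instructions $\lambda(t,j)^{-t}$ along a monotone path from $0$ to $\tau(x)$, and this path lies in $B_2(x)$. We draw two conclusions. Firstly, $\Psi^\mu_x$ depends only on $\mu$ on $B_2(x)$. Secondly, $g(\tau)T_{-\tau}$ preserves $H_x$, by Lemma~\ref{lem:rules}(2). Therefore $\Psi_x^\mu$ maps
\[\{([x,\mu],z):z\in Z\}\ \cup\ \{z^*:H_x(z)=[x,\mu]\}\]
bijectively onto the set of points with register $[x,\mu]$. We obtain a bijective prefix map $\Theta:P\times(Z\sqcup\Phi)\to Z$ by setting
\begin{align*}
\Theta(x,(\mu,z))&=([x,\mu],z)\,\Psi^\mu_x,\\
\Theta(x,z)&=z^*\,\Psi^\mu_x,\qquad\text{where }H_x(z)=[x,\mu].
\end{align*}
In the second formula, $\mu$ may be replaced by any mode which agrees with the view of $z$ on $B_2(x)$. The map $\Theta$ preserves labels: in both cases the image has label $\sigma_x(c(0))$, where $c$ gives the labels of $\mu$, and in the second case $c(0)=\ell(z)$.

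Finally we check equivariance. Let $x'=x+\e_i$. By \eqref{eq:gauge}, adding $\e_i$ to the two points above gives
\[([x',\mu],z)\,\Psi^\mu_{x'}\qquad\text{and}\qquad z^*\,\Psi^\mu_{x'}.\]
If $x'\in P$, these are $\Theta(x',(\mu,z))$ and $\Theta(x',z)$, because $B_2(x')\subseteq F(x)$.

Otherwise $x''=x'-L\e_i$ lies in $P$, and
\[\Psi^\mu_{x'}=\overline{\beta(0,i)}\;\Psi^{\mu^+}_{x''}.\]
The first point is then $\Theta(x'',(\mu,z)+\e_i)$. For the second, recall that $\mu$ agrees with the view of $z$ on $F(x)$, which contains $0$ and $\e_i$. So $z\,\beta(0,i)=z+\e_i$. By the first paragraph of this proof, $\mu^+$ agrees with the view of $z+\e_i$ on $F(x)-\e_i\supseteq B_2(x'')$. The second point is therefore $\Theta(x'',z+\e_i)$, as required.
\end{proof}

\section{Placing the Language in a Lattice}\label{sec:lattice}

Let $\LL$ have a contracting adjacency, and let $S$ be a finite symmetric set of admissible permutations. Here we give each word an address in one of a sequence of lattices. A \emph{site} is a pair $(n,a)$, with \emph{level} $n\ge0$ and $a\in\Z^k$.

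\begin{prop}\label{prop:lattice}
There exist integers $k$ and $L\ge2k+13$, together with:
\begin{enumerate}
\item a substitution on a finite set $A$, with a \emph{blank} symbol fixed by every $\sigma_p$;
\item functions $c_n:\Z^k\to A$ with $c_{n+1}=c_n^\sigma$, where $c_0$ is blank outside a finite set;
\item a finite set $I(\alpha)$ for each $\alpha\in A$, which is empty if $\alpha$ is blank;
\item an identification of $\LL$ with $\{(n,a,i):i\in I(c_n(a))\}$.
\end{enumerate}
Under this identification, each $s\in S$ sends $(n,a,i)$ to one of
\begin{equation}\label{eq:moves}
(n,a+b,i'),\qquad(n+1,La+b,i'),\qquad(n-1,(a-b)/L,i').
\end{equation}
The choice among the three, and the values of $b$ and $i'$, depend only on $s$, $c_n(a)$ and $i$.
\end{prop}

Choose $m\ge1$ large enough to serve in (C2) for $N=90$, and in the definition of admissibility for every $s\in S$. Let $V_n$ be the set of words of $\LL$ of length $nm$. Deleting the last \emph{block} of $m$ letters from $u\in V_n$ gives its \emph{parent} $u^-$. Let $d$ be the path metric of $\sim$ on $V_n$, which may take the value $\infty$. Then
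\begin{equation}\label{eq:contract}
d(u^-,v^-)\le\lceil d(u,v)/90\rceil.
\end{equation}

\subsection{Colours and coordinates}
Call $u,v\in V_n$ \emph{close} if $d(u^-,v^-)\le2$. By (C1), there is $\Delta$ such that each word is close to at most $\Delta$ others. We colour each $V_n$ with $\Delta+1$ colours so that distinct close words have different colours.

Colour the empty word arbitrarily. Given the colouring of $V_{n-1}$, tag each $u\in V_n$ with its last block and the colour of $u^-$. Distinct close words have different tags, as their parents are equal or close. Take the tags in a fixed order, and give each word the least colour not yet given to a word close to it. There are boundedly many tags, so the colour of $u$ is decided within a bounded distance of $u^-$.

For each colour $\gamma$ and each parity $\epsilon\in\{0,1\}$, define an integer function $f=f_{\gamma,\epsilon}$ as follows. It is $0$ on the empty word, and for $u\in V_n$ with $n\ge1$ we put
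\[f(u)=\min_{v\in V_n}\bigl(3f(v^-)+d(u,v)\bigr)+\eta(u).\]
Here $\eta(u)=0$ unless $n\equiv\epsilon\pmod 2$. In that case $\eta(u)=\max(0,90-D)$, where $D$ is the distance from $u$ to the set of words whose parent has colour $\gamma$.

Both terms are $1$-Lipschitz, so $f$ is $2$-Lipschitz on each $V_n$. By \eqref{eq:contract},
\[3f(v^-)+d(u,v)\ge3f(u^-)-6\lceil d(u,v)/90\rceil+d(u,v).\]
So the minimum is attained within distance $6$ of $u$, and lies between $3f(u^-)-6$ and $3f(u^-)$. Put $k=2(\Delta+1)$, and let $\xi(u)\in\Z^k$ have the numbers $f_{\gamma,\epsilon}(u)$ as coordinates.

\begin{lemma}\label{lem:inj}
A word of $V_n$ is determined by its colour and its value of $\xi$.
\end{lemma}

\begin{proof}
Let $u,v\in V_n$ be distinct. If $u^-\sim v^-$, then $u$ and $v$ have different colours. Otherwise, write $u_l,v_l$ for their prefixes in $V_l$, and let $j\le n-1$ be least with $u_j\not\sim v_j$. Take $f=f_{\gamma,\epsilon}$, where $\gamma$ is the colour of $u_j$ and $\epsilon\equiv j+1$. Put $\delta_l=f(u_l)-f(v_l)$.

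We have $|\delta_{j-1}|\le2$. As $\eta$ vanishes on $V_j$, we get $|\delta_j|\le12$. So the minima for $u_{j+1}$ and $v_{j+1}$ differ by at most $42$. Clearly $\eta(u_{j+1})=90$. A word within distance $90$ of $v_{j+1}$ has its parent adjacent to $v_j$. That parent is distinct from $u_j$ and close to it, so it does not have colour $\gamma$. Hence $\eta(v_{j+1})=0$, and $\delta_{j+1}\ge48$.

Finally $\delta_{l+1}\ge3\delta_l-96$ for all $l$. Therefore $\delta_n\ge48$, and $\xi(u)\ne\xi(v)$.
\end{proof}

\subsection{Finitely many pictures}
Fix deterministic automata for $\LL$, for $\sim$, and for the graphs of the elements of $S$. The \emph{picture} of $v\in V_n$ is the isomorphism type of the ball of radius $r$ about $v$, with $v$ distinguished and with the following marks. Each word $v'$ carries its state in the automaton for $\LL$, its colour, and the vector $\xi(v')-\xi(v)$. Each ordered pair of words carries its states in the other automata. For a given $r$ there are finitely many pictures.

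From the marks we can read off the children of the words in the ball, and the states of these children and of their pairs. The colour of a child $u$, and the vector $\xi(u)-3\xi(u^-)$, are computed from the marks within a fixed distance $r_0$ of $u^-$. Choose $r\ge\lceil r/90\rceil+r_0+1$. Then \eqref{eq:contract} and induction on $j$ give the following.

\begin{lemma}\label{lem:pictures}
Let $v'\sim v$, and let $y$ be a sequence of $j\ge1$ blocks. The picture of $v$, the position of $v'$ in it, and $y$ together determine whether $v'y\in\LL$. If so, they determine the picture of $v'y$ and the vector $\xi(v'y)-3^j\xi(v)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
Choose $h$ with $L=3^h\ge2k+13$. Call the words of $V_{nh}$ the \emph{anchors} of level $n$. Each $u\in\LL$ is uniquely $vy$, with $v$ an anchor and $|y|<hm$. If $v$ has level $n$, give $u$ the address $(n,\xi(v),i)$, where $i$ consists of $y$ and the colour of $v$. Distinct words have distinct addresses, by Lemma~\ref{lem:inj}.

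The \emph{type} of an anchor $v$ of level $n\ge1$ consists of the picture of its prefix $v^\circ\in V_{(n-1)h}$ and the last $h$ blocks of $v$. The empty word has a type of its own. By Lemma~\ref{lem:pictures}, the type of $v$ determines its picture, and so its colour. Let $c_n'(a)$ be the set of types of the anchors $v$ of level $n$ with $\xi(v)=a$. This set determines which $i$ occur in addresses $(n,a,i)$.

By the same lemma, $c'_{n+1}(La+p)$ is determined by $p$ and the values of $c'_n$ within a bounded distance of $a$. Let $c_n(a)$ be the patch $b\mapsto c'_n(a+b)$, for $\|b\|\le r'$. If $r'$ is large, then $c_{n+1}(La+p)$ is a function $\sigma_p$ of $c_n(a)$, independent of $n$ and $a$. Let $A$ be the set of patches which occur, with the patch of empty sets as the blank. This gives (1)--(4).

Now let $s\in S$, and let $u=vy$ have level $n\ge1$. By admissibility, $us$ has level $n-1$, $n$ or $n+1$, and $us=v'y'$ with $v'\sim v^\circ$. The pair $(v',y')$ is the unique one accepted by the automaton for $s$, so it can be read from the type of $v$ and from $y$. By Lemma~\ref{lem:pictures}, so can the last entry of the address of $us$, and the positions of both anchors relative to $\xi(v^\circ)$. In each case of \eqref{eq:moves}, the multiples of $\xi(v^\circ)$ cancel in $b$. As $c_n(a)$ and $i$ determine the type of $v$ and the word $y$, the last assertion follows. At level $0$, they determine $u$ itself.
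\end{proof}

\section{From the Lattice to $nV$}

We now prove Theorem~\ref{thm:main}. Let $G$ be generated by $S$, and keep the notation of Proposition~\ref{prop:lattice}. We first build one labelled space which looks locally like all the levels $c_n$ at once. Then we let $G$ act by the rules \eqref{eq:moves}.

\subsection{A space with roots}
Repeat $c_0$ periodically, with a period so large that the copies of its non-blank part are separated by blank cells. This gives a finite labelled space $\Omega_0$, which is a quotient of $\Z^k$. Put $\Omega_{n+1}=\Omega_n^\sigma$. Then $\Omega_n$ has the same patterns as $c_n$. Choose $N$ such that every pattern of every $c_n$ occurs in one of $c_0,\dots,c_N$. Apply Proposition~\ref{prop:machine} to $\Omega=\Omega_0\sqcup\dots\sqcup\Omega_N$, and let $\Phi_n$ be the part of $\Phi$ lying over $\Omega_n$.

Suppose a labelled space $Y$ has a morphism to a refinement $E^\sigma$, with $E$ finite. Let $Y_0$ be the preimage of $\{0\}\times E$. Label it from $E$, and let $t\in\Z^k$ act on it as $Lt$. Then $(p,y)\mapsto y+p$ is an isomorphism $Y_0^\sigma\to Y$, and $Y_0$ has a morphism to $E$.

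Applying this $n$ times, we find labelled stack spaces $\Phi_{n,0},\dots,\Phi_{n,n}=\Phi_n$, with $\Phi_{n,j}^\sigma\cong\Phi_{n,j+1}$ and with morphisms $\Phi_{n,j}\to\Omega_j$. Put
\[W=Z\ \sqcup\bigsqcup_{0\le j\le n\le N}\Phi_{n,j},\qquad W_0=\bigsqcup_{0\le n\le N}\Phi_{n,0}.\]
Every pattern of $W$ is a pattern of some $c_n$. Since $(Z\sqcup\Phi)^\sigma\cong Z$, we have
\[W^\sigma\cong W\setminus W_0.\]
Let $wD$ be the image of $(0,w)$ under this isomorphism. Then $D$ is an injective prefix map with clopen image, and $(w+a)D=wD+La$. Each point outside $W_0$ is uniquely $wD+p$ with $p\in P$. It has label $\sigma_p(\ell(w))$, and we call $w$ its \emph{parent}. In the same way, the parent of the site $(n+1,La+p)$ is $(n,a)$.

Given $w_0\in W$ and a site $(n_0,a_0)$, define a map from the sites of level at least $n_0$ to $W$ by
\[\iota(n_0+j,\ L^ja_0+b)=w_0D^j+b.\]
Call this a \emph{comparison map}. It satisfies
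\[\iota(n,a+b)=\iota(n,a)+b,\qquad\iota(n+1,La)=\iota(n,a)D.\]
We say that $\iota$ is \emph{correct} at $(n,a)$ if $\iota(n,a)$ is defined and has label $c_n(a)$. If $\iota$ is correct at a site, then it is correct at all descendants of that site.

\subsection{The action of $G$}
Let $\XX=\{(w,i):w\in W,\ i\in I(\ell(w))\}$, which is a stack space of dimension $M$.

\begin{lemma}\label{lem:model}
For every $(w,i)\in\XX$ and $l\ge1$, there are a comparison map $\iota$ and a word $u=(n,a,i)\in\LL$ with $\iota(n,a)=w$, such that $\iota$ is correct at the site of $ug$ whenever $g$ is a product of at most $l$ elements of $S$.
\end{lemma}

\begin{proof}
Suppose first that $w$, or one of its ancestors, is a point $w_0\in W_0$. The label of $w$ is not blank, so neither is that of $w_0$. Hence $w_0$ lies over the point of $\Omega_0$ given by a non-blank site $(0,a_0)$. The corresponding comparison map is correct at all non-blank sites of level $0$, and so at all non-blank sites. Also $w$ is the image of a descendant of $(0,a_0)$, which gives $u$.

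Otherwise $w$ has ancestors in every generation. Let $K$ bound $\|b\|$ in \eqref{eq:moves}, and choose $j\ge l$ with $lKL^{l-j}<1/2$. Write $w=w_0D^j+b_0$ with $b_0\in\{0,\dots,L^j-1\}^k$. The set
\[F=\{\lfloor y\rfloor:y\in\mathbb R^k,\ \|y-b_0/L^j\|<1/2\}\]
is a cell containing $0$. The pattern $b\mapsto\ell(w_0+b)$ on $F$ occurs in some $c_{n_0}$ on $a_0+F$. The corresponding comparison map is correct at all descendants of these sites. Put $u=(n_0+j,\ L^ja_0+b_0,\ i)$.

Along a path of at most $l$ moves from $u$, the level $n$ is at least $n_0+j-l$. Each move changes $a/L^{n-n_0}$ by at most $KL^{l-j}$. So the path stays among the descendants of $a_0+F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s\in S$ and $(w,i)\in\XX$. The data $s$, $\ell(w)$ and $i$ select one case of \eqref{eq:moves}, together with $b$ and $i'$. Accordingly, define $(w,i)s$ to be
\[(w+b,i'),\qquad(wD+b,i'),\qquad\text{or}\qquad((w-b)D^{-1},i').\]
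In the situation of Lemma~\ref{lem:model}, these rules carry the image of a word $u$ to the image of $us$, for up to $l$ consecutive moves. In particular they are always defined, and give prefix maps $\XX\to\XX$. Moreover, a product of elements of $S$ which is trivial in $G$ returns $u$ to itself, and so fixes $(w,i)$. Thus $G$ acts on $\XX$ by bijective prefix maps.

To see that the action is faithful, take $w_0\in W_0$ lying over $0\in\Omega_0$, and the comparison map $\iota$ sending $(0,0)$ to $w_0$. As in the lemma, $\iota$ is correct at all non-blank sites. So $(n,a,i)\mapsto(\iota(n,a),i)$ is an equivariant map $\LL\to\XX$.

This map is injective. Indeed, by taking parents of $\iota(n,a)$ until we reach $W_0$, we recover $n$, the residue of $a$ modulo $L^n$, and the point $w_0+\lfloor a/L^n\rfloor$. That point determines $\lfloor a/L^n\rfloor$, because the non-blank sites of $c_0$ have distinct images in $\Omega_0$. As $G$ acts faithfully on $\LL$, it embeds in the group of bijective prefix maps of $\XX$, which is $nV$ with $n=M$.
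\end{proof}

\section{Hyperbolic, Contracting, and Nilpotent Groups}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Let $G$ be hyperbolic. Fix a finite ordered symmetric generating set, and let $\LL$ be the set of shortlex normal forms, which we identify with $G$. We use two standard facts. Firstly, $\LL$ is a prefix-closed regular language of geodesics, and right multiplication by any element of $G$ has regular graph \cite[\S\S2.5, 3.4]{ECHLPT}. Secondly, there is $\delta$ such that geodesic words $u,v$ satisfy
\[d_G(u[j],v[j])\le\delta\qquad\text{for all }j\le\tfrac12\bigl(|u|+|v|-d_G(u,v)\bigr).\]
This is the thin triangles condition \cite[III.H.1.17]{BH}.

Put $u\sim v$ when $|u|=|v|$ and $d_G(u,v)\le\delta$. This relation is regular and satisfies (C1). A chain of $N$ adjacencies has $d_G(u,v)\le N\delta$, so (C2) holds with any $m\ge N\delta/2$. Right multiplication by a generator is admissible, with $m=1$. Now apply Theorem~\ref{thm:main} to the right regular action.
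\end{proof}

Recall from \cite{Nek} that a group $G$ acting faithfully on $X^*$, preserving lengths, is \emph{self-similar} if for all $g\in G$ and $v\in X^*$ there is a \emph{section} $g|_v\in G$ with $(vw)g=(vg)(w\,g|_v)$ for all $w$. It is \emph{contracting} if there is a finite set $\mathcal N$ such that, for each $g$, we have $g|_v\in\mathcal N$ for all sufficiently long $v$.

\begin{proof}[Proof of Theorem~\ref{thm:contr}]
Let $G$ be finitely generated and contracting. We may take $\mathcal N$ symmetric and containing $1$. Let $\LL=X^*$, and let $G$ act on words read from right to left. Put $u\sim v$ when $v\in u\mathcal N$. Each element of $G$ has finitely many sections, and length-preserving regular relations are closed under reversal. So $\sim$, and the graph of each $g\in G$, are regular. Deleting the last $j$ letters of $u$ and $ug$ gives words related by a section of $g$ at depth $j$. This gives (C2) and admissibility, and (C1) is clear. So Theorem~\ref{thm:main} applies.

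Next let $U$ be the group of upper unitriangular integer matrices of a given size. Let $\theta$ multiply the $(i,j)$ entry by $2^{j-i}$. This is an injective endomorphism with image of finite index, and $\bigcap_nU\theta^n=1$. Choose right coset representatives $r_x$, for $x\in X$, of $U\theta$. The equation
\[r_x\,g=(g|_x\,\theta)\,r_{xg}\]
defines a self-similar action. Its $n$th level is the action on the cosets of $U\theta^n$, so it is faithful. In a left-invariant Carnot--Carath\'eodory metric on the real unitriangular group, $\theta$ doubles distances. Hence the distances from the identity satisfy $\bigl|g|_x\bigr|\le|g|/2+C$ for a constant $C$. Balls contain finitely many elements of $U$, so the action is contracting, and $U$ embeds in some $nV$.

A finitely generated virtually nilpotent group has a subgroup of finite index which embeds in such a group $U$ \cite[Chapters 1 and 5]{Segal}. The induced action is a faithful action by prefix maps on finitely many copies of $\CC^n$, so the whole group embeds in $nV$.
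\end{proof}

\section{Open problems}

The dimension which our proof produces is very large, and we have made no effort to reduce it.

\begin{question}
What is the least $n$ for which a given hyperbolic group embeds in $nV$? Is it controlled by the dimension of the boundary? Does $2V$ contain the Heisenberg group?
\end{question}

Our charts need stacks which grow and shrink independently. We do not see how to imitate this with the synchronizing transducers of \cite{BCMNO}.

\begin{question}
Does every hyperbolic group, or every finitely generated nilpotent group, embed in $\mathrm{Out}(V)$?
\end{question}

\begin{question}
Do $\mathrm{SL}_3(\Z)$ and the mapping class groups of closed surfaces embed in Brin--Thompson groups?
\end{question}

\end{document}
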